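\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\CP{\mathbb{CP}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\om{\omega}\def\Om{\Omega}\def\Si{\Sigma}\def\Ga{\Gamma}
\def\ep{\epsilon}\def\de{\delta}\def\la{\lambda}\def\si{\sigma}
\def\pd{\partial}\def\w{\wedge}\def\sm{\setminus}\def\ti{\tilde}
\begin{document}
\title{A special Lagrangian fibration of the quintic 3-fold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quintic 3-fold $Z_0\cdots Z_4=t(Z_0^5+\cdots+Z_4^5)$, for small $t\ne0$, has a K\"ahler metric for which the whole manifold is fibred over ${\cal S}^3$ by {\it special Lagrangian} 3-tori and singular fibres. The metric is almost Calabi--Yau, and is not claimed to be Ricci-flat. The fibration is not smooth, and its discriminant has pieces of codimension one, over which the fibres have $T^2$-cone singularities. Thus behaviour that Joyce found on open subsets of $\C^3$ occurs on a compact 3-fold.
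\end{abstract}

\section{Introduction}

The SYZ Conjecture \cite{SYZ} predicts that a Calabi--Yau 3-fold near a large complex structure limit is fibred by special Lagrangian (SL) tori, some of them singular. Joyce \cite{Joy} constructed $\mathrm U(1)$-invariant SL fibrations of open subsets of $\C^3$ which are not smooth, and whose singular fibres occur in codimension one. He argued that fibrations of compact {\it almost Calabi--Yau} 3-folds, in which the K\"ahler metric need not be Ricci-flat, should look the same, supposing that they exist. We shall construct such a fibration on the quintic
\[
X_t=\bigl\{Z_0Z_1Z_2Z_3Z_4=t(Z_0^5+\cdots+Z_4^5)\bigr\}\subset\CP^4 .
\]

\begin{theorem}\label{main}
For all sufficiently small $t\in\C^*$ there exist a holomorphic volume form $\Om$ on $X_t$, a smooth K\"ahler form $\om$ in any given K\"ahler class, and a special Lagrangian fibration $f:X_t\to{\cal S}^3$ of $(X_t,\om,\Om)$ with connected fibres, such that:
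\begin{itemize}
\item[\rm(i)] Over a dense open subset of the base, $f$ is a smooth $T^3$-bundle.
\item[\rm(ii)] In some open subset of the base the discriminant is a nonempty topological surface. The fibres over this surface have finitely many singular points, each with the Harvey--Lawson $T^2$-cone as tangent cone.
\item[\rm(iii)] There is no smooth structure on the base for which $f$ is smooth.
\end{itemize}
\end{theorem}

The earlier compact examples that I know of come from finite quotients of $T^6$ or $K3\times T^2$. Gross and Wilson \cite{GW} use a degenerate metric on Borcea--Voisin 3-folds, Goldstein \cite{Gol1} uses a K\"ahler metric on one of them, and Hashimoto and Kanazawa \cite{HK} treat free quotients. For the quintic there are topological and Lagrangian models \cite{Gro1,CBM}. Ruan \cite{Ruan} constructed SL fibrations of open subsets of toric hypersurfaces, with nonsingular fibres, for almost Calabi--Yau metrics. He remarked that no global example with codimension one discriminant was known on a compact 3-fold. For the Ricci-flat metric, Li \cite{Li1,Li2} obtains SL fibrations of open sets of nearly full measure, again without singular fibres. As far as I know, Theorem \ref{main} gives the first SL fibration of a whole quintic, for any K\"ahler metric.

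The proof exploits the freedom to choose $\om$. We make $\om$ invariant under local holomorphic actions of $\mathrm U(1)$ near the coordinate planes of $\CP^4$, and of $T^2$ near the coordinate lines. Two difficulties remain. First, the $\mathrm U(1)$-reduced equation is singular along a curve, and has variable coefficients. Second, the two local actions do not agree, and must be joined across a family of singular fibres. We join them in infinitely many steps, each of which keeps one circle of symmetry.

Section \ref{s2} gives background and two preliminary results. Section \ref{s3} constructs a K\"ahler form on $(\C^*)^2$, which we use in \S\ref{s4} to overcome the first difficulty. Section \ref{s5} deals with the second. In \S\ref{s6} we assemble the pieces, and say what remains open.

We write $C,c$ for positive constants, and put $d^cg=g_s\,d\theta-g_\theta\,ds$ in a holomorphic coordinate $s+i\theta$. A {\it potential} is a smooth strictly plurisubharmonic function.

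\section{Special Lagrangian geometry}\label{s2}

\subsection{SL submanifolds and fibrations}

\begin{definition}
Let $M$ be a complex $m$-manifold with K\"ahler form $\om$ and holomorphic volume form $\Om$. An $m$-submanifold or integral current is {\it special Lagrangian} if $\om$ and $\Im\Om$ vanish on it and $\Re\Om$ orients it. As in \cite[\S3]{Joy}, an {\it SL fibration} is a continuous map onto a Hausdorff space, each of whose fibres is the support of a compact SL integral current without boundary. Its {\it discriminant} is the set of points over which it is not locally a smooth submersion.
\end{definition}

We use the following standard facts.
\begin{itemize}
\item[(A)] SL currents are calibrated for a conformally rescaled metric \cite{HL,Joy}. So a sequence of SL cycles of locally bounded mass has a subsequence converging as currents, and locally in the Hausdorff sense. Density is upper semicontinuous, and by Allard's Theorem the convergence is smooth near smooth points of multiplicity one \cite{Sim}.
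\item[(B)] A compact immersed SL $m$-fold $N$ has a smooth moduli space of dimension $b^1(N)$. It persists under deformations of $(\om,\Om)$ which keep $[\om|_N]=[\Im\Om|_N]=0$ \cite{McL}, \cite[\S2.2]{Joy}. Hence a nonsingular SL fibration persists, over compact subsets of the base, under such deformations that are small in $C^k$, for a fixed large $k$. The new fibres are the only SL tori $C^1$-close to the old ones.
\item[(C)] Suppose $\mathrm U(1)$ acts near a compact connected nonsingular SL 3-fold $N$, preserving $\om,\Om$, with moment map $\mu$. Then $\mu|_N$ satisfies a weighted Laplace equation, so it is constant and $N$ is invariant. Invariant SL 3-folds in a regular level of $\mu$ correspond to SL surfaces in the K\"ahler quotient.
\item[(D)] Give $\{z_1z_2z_3w=t(1+w^5)\}$, or its subset $z_3\ne0$, the volume form $i\,d\log z_1\w d\log z_2\w d\log w$ and an exact K\"ahler form invariant under the 2-torus rotating the $z_j$. Then the level sets of the two moment maps and $\log|w|$ are SL \cite{Gol2,Gro2}. The compact ones form an SL fibration over an open subset of $\R^3$.
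\end{itemize}

\subsection{SL tori in complex surfaces}

When $m=2$, the SL planes are the complex lines of an almost complex structure $J$ with $c_1=0$, compatible with the symplectic form $\Re\Om$. So SL cycles are $J$-holomorphic curves with multiplicities \cite{RT}. We may use positivity of intersections, unique continuation, adjunction and Gromov compactness \cite{MS}. By {\it area} we mean $\int\Re\Om$.

For $n=0$ or 5 let $Y_n=\{\xi_1\xi_2=1+w^n\}\subset\C^2\times\C^*$, with $\Om=-d\log\xi_1\w d\log w$. Thus $Y_0=(\C^*)^2$. Let $\phi_0$ be a potential invariant under $(e^{i\theta}\xi_1,e^{-i\theta}\xi_2)$, and suppose that $\Pi_0=(d^c\phi_0(\pd_\theta),\log|w|)$ is a proper map onto $\R^2$. Its fibres are SL tori, except that for $n=5$ the fibre over 0 is a cycle of five spheres. Let $F$ be their class. The intersection form of $Y_n$ is negative semidefinite with kernel $\Z F$.

Call an embedded SL torus $L$ for a potential $\phi$ {\it admissible} if it has class $F$ and $H_1(L)\to H_1(Y_n)$ is onto. Let $\gamma\in H_1(L)$ be Poincar\'e dual to $d\arg w/2\pi$, and put
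\begin{equation}\label{per}
\Pi(L)=\frac1{2\pi}\Bigl(\int_\gamma d^c\phi,\ \int_\gamma\vartheta\Bigr),\qquad d\vartheta=\Im\Om .
\end{equation}
We choose $\vartheta$ and the sign of $\gamma$ so that this gives $\Pi_0$ when $\phi=\phi_0$.

\begin{proposition}\label{surf}
Let $\phi$ be a potential equal to $\phi_0$ outside a compact set. Then \eqref{per} extends to a proper SL fibration $\Pi:Y_n\to\R^2$, whose fibres are connected cycles of class $F$. It is a submersion with admissible fibres, except over $0$ when $n=5$. It varies continuously in smooth families, and every compact connected SL cycle lies in a fibre.
\end{proposition}

Some condition at infinity is needed here \cite{Yuan}. The method is the usual one for foliations by $J$-holomorphic curves \cite{HLS}.

\begin{proof}
Put $\phi_s=(1-s)\phi_0+s\phi$. As $F$ has zero intersection with every class, a compact connected SL cycle which meets a connected SL cycle of class $F$ is contained in it. So admissible tori for $\phi_s$ are disjoint, and those which are not fibres of $\Pi_0$ stay in a fixed compact set.

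An infinitesimal deformation $\nu\ne0$ of $L$ solves a Cauchy--Riemann equation on a bundle of degree zero, and so has no zeroes. The closed 1-forms $\iota_\nu\om$ and $\iota_\nu\Im\Om$ on $L$ then have nowhere zero wedge product, so they cannot both have zero period on $\gamma$. By (B), admissible tori foliate an open set, and $(s,L)\mapsto(s,\Pi(L))$ is a local diffeomorphism.

Consider a Gromov limit of admissible tori. If the domain does not degenerate, the genus one component surjects onto $H_1(Y_n)$, and so covers a simple curve of genus one. By adjunction the class of this curve has nonnegative square, so it is a multiple of $F$. Comparing areas, the limit is an admissible torus. If the domain degenerates, an essential simple loop shrinks to a point. Then $n=5$, the loop is $\pm\gamma$, and $\Pi\to0$. Hence our local diffeomorphism is proper, provided we omit $\Pi=0$ when $n=5$. It is bijective, since it is so for $s=0$.

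Let $n=5$, and let $E$ be the set of accumulation points of the tori as $\Pi\to0$. It is compact and connected. It is a union of supports of limit cycles, any two disjoint or equal. There are only countably many of these. Indeed, admissible tori with $\Pi=0$ are isolated, and spheres of square $-2$ are determined by their classes. The remaining possibility is a sphere of class $F$ with one node, as a cusp would kill $H_1$, and this is isolated by (B). By Sierpi\'nski's Theorem a continuum is not a nontrivial countable disjoint union of closed sets, so $E$ is the support of one cycle. It does not separate $Y_5$, so it is the whole complement of the tori with $\Pi\ne0$. Put $\Pi=0$ on $E$. Continuity, also in families, follows from the properness above.
\end{proof}

\subsection{$\mathrm U(1)$-invariant SL cones}

Let $\mathrm U(1)$ act on $\C^3$ with weights $(1,-1,0)$, and put $p=z_1z_2$, $q=z_3$. The level $|z_1|=|z_2|$ contains the two Harvey--Lawson $T^2$-cones $q=\pm\bar p\,|p|^{-1/2}$ of \cite{HL}. Invariant cones are well understood \cite{Has}, and we need only the following.

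\begin{lemma}\label{cone}
An invariant SL cone in $\{|z_1|=|z_2|\}$ of density less than $2$ has multiplicity one. It is a plane, or one of these two cones, which have density $\pi/\sqrt3$.
\end{lemma}

\begin{proof}
Where $p\ne0$, the SL equations say that the link projects to a union of orbits of $\dot q=2i\bar p$, $\dot p=-2i|p|\bar q$ in $\{2|p|+|q|^2=1\}$. The link has area $2\pi\int2|p|\,dt=2\pi\int|dq|$, so the density is $\frac12\int|dq|$. The quantity $j=2\Re(pq)=\Im(\bar q\dot q)$ is conserved, and $s=|q|^2$ satisfies
\[
\tfrac14\dot s^2=s(1-s)^2-j^2=(s-s_1)(s_2-s)(s_3-s)=:g(s),\qquad s_1\le s_2\le1\le s_3\le\tfrac43 .
\]
Orbits with $j=0$ give planes. Those with $s_1=s_2=\frac13$ give the two $T^2$-cones. On any other orbit, during one period of $s$ the curve $q$ has length
\[
\int_{s_1}^{s_2}\frac{(1-s)\,ds}{\sqrt g}\ge\frac\pi{\sqrt{s_3}}\Bigl(1-\frac{s_1+s_2}2\Bigr)=\frac{\pi\sqrt{s_3}}2\ge\frac\pi2,
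\]
and $\arg q$ changes by $\Theta=|j|\int_{s_1}^{s_2}ds/(s\sqrt g)$ in absolute value. Using $s_3^{-1/2}<(s_3-s)^{-1/2}\le s_3^{1/2}/(s_3-s)$ gives
$\pi<\Theta\le\pi+\pi\bigl(\frac{s_3-1}{3s_3-1}\bigr)^{1/2}\le\frac{4\pi}3$.
So the orbit needs at least three periods to close, and contributes density at least $3\pi/4>2$.
\end{proof}

\section{A K\"ahler form adapted to a pair of pants}\label{s3}

Let $Y=\{W_0W_1W_2\ne0\}\subset\CP^2$, let $\Si\subset Y$ be the line $\sum W_j=0$, and let $\Ga$ be its real locus, which consists of three arcs. On the $j$th {\it leg}, for $j\in\Z_3$, we use $w=-W_{j+1}/W_j$ and $z=W_{j+2}/W_j$, with $z$ small. Then $\Si=\{w=1+z\}$. The form $\Om_Y=-d\log w\w d\log z$ and the flat potential
\[
Q=Q(\log|w|,\log|z|),\qquad Q(a,b)=\tfrac14a^2+\tfrac13(b-\tfrac12a)^2,
\]
do not depend on $j$.

\begin{definition}
Suppose $(Y,\om,\Om_Y)$ is fibred by SL tori. A point of $\Si$ is {\it transverse} if the fibre through it is transverse to $\Si$ there. It is {\it flat} if near it there are holomorphic coordinates $(p,q)$ with $\Si=\{p=0\}$, in which $\om$ and $\Om_Y$ have constant coefficients.
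\end{definition}

After a linear change we then have, up to positive constant factors,
\begin{equation}\label{std}
p=v+iy,\quad q=x+iu,\quad\Om_Y=i\,dp\w dq,\quad\om=dv\w dy+dx\w du .
\end{equation}
A graph $(u,v)(x,y)$ of bounded slope is SL for $\om+dd^c\varphi$ when
\begin{equation}\label{lin}
u_x=v_y,\qquad v_x+u_y=-\varphi_{vx}-\varphi_{uy}+O\bigl(|dd^c\varphi|\,|\nabla(u,v)|\bigr).
\end{equation}

\begin{theorem}\label{plane}
Given $R>1$ and $\ep_0>0$, there exist a potential $\phi$ on $Y$, a number $\de>0$, and holomorphic coordinates $(w',z')$ on each bidisc $\{|w|\le e^{R+2},\,|z|\le\de\}$, such that:
\begin{itemize}
\item[\rm(a)] $\|\phi-Q\|_{C^2}<\ep_0$, and $\phi-Q$ tends to zero at infinity with all its derivatives. The functions $\log(w'/w)$ and $\log(z'/z)$ are holomorphic, smaller than $\ep_0$, and zero at $z=0$.
\item[\rm(b)] For $|\log|w||\le R$ and $|z|\le\de$ we have $\Si=\{w'=1\}$, $\Om_Y=-d\log w'\w d\log z'$, and $\phi=Q(\log|w'|,\log|z'|)+\Re h$ with $h$ holomorphic and $O(z)$.
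\item[\rm(c)] $Y$ is fibred by SL tori, and every point of $\Si$ is transverse or flat. Near the nontransverse points we may choose flat coordinates with $|p|$ single-valued, and with $p=\log w'$ on the legs. Some fibre meets $\Si$, and does so only at transverse points.
\end{itemize}
\end{theorem}

\begin{proof}
All potentials will be invariant under complex conjugation, which therefore preserves each fibre. Let $\cal T$ be the Jacobian of the restriction of the fibration to $\Si$. It is odd under conjugation. For $Q$ the fibration is $(\log|w|,\log|z|)$, and $\cal T$ vanishes exactly on $\Ga$, to first order.

\smallskip\noindent{\it Step 1: straightening the legs.}
Let $\de$ be small. Put $\si=\log|z/\de|$, $w'=w/(1+z)$ and $\theta=\arg z-\frac12\arg w$, where $|\arg w|\le\pi$. On each leg we add three terms to $Q$, all cut off in $R\le|\log|w||\le R+1$. The first is
\[
\chi_1(\si)\bigl(Q(\log|w'|,\si)-Q(\log|w|,\si)\bigr),
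\]
where $\chi_1=1$ for $\si\le-1$ and $\chi_1=0$ for $\si\ge1$. The second is $|w'-1|^2$ times a function of size $O(\de)$ supported in $|\si|\le1$, chosen so that the volume form along $\Ga$ remains that of $Q$. The third is
\[
K\de\,\chi_2(\si)\,\beta(\arg w)\log|w|\cos\theta .
\]
Here $K$ is large, $0\le\chi_2\le1$ is 1 for $|\si|\le4$ and 0 for $|\si|\ge5$, and $\beta\not\equiv0$ is even, of one sign, and supported in $1\le|\arg w|\le2$. So the third term vanishes near $\Si$. Call the result $\phi_1$. It has an SL fibration by (B).

By \eqref{lin}, the first order effect of the third term on a torus near $|w|=1$ is to add $K\de\chi_2\,\alpha(\arg w)\cos\theta$ to $\log|w|$. Here $\alpha$ is $2\pi$-antiperiodic and solves $\alpha''-c_1\alpha=c_2\beta$, with $c_1,c_2>0$. The Green's function with pole 0 is a multiple of $\sinh\bigl(\sqrt{c_1}(\pi-|\arg w|)\bigr)$, which has one sign. So we can choose the sign of $\beta$ to make $\alpha(0)<0$. On $\Si$ we have $\log|w|=|z|\cos\theta+O(|z|^2)$. Hence for $-4\le\si\le6$, up to a nonzero factor,
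\[
{\cal T}=\bigl(|z|+K\de\chi_2|\alpha(0)|\bigr)\sin\theta+E_1+E_2 .
\]
The error $E_1$ comes from the first two terms. It is $O(\de)$ in $C^1$ independently of $K$, and vanishes for $\si\ge2$. The error $E_2$ is $O(K^2\de^2)$ in $C^1$. Both vanish where $\sin\theta=0$, by symmetry. Take $K$ large and then $\de$ small. Then
\begin{equation}\label{fold}
\text{on $\Si\sm\textstyle\bigcup\{\si<-4\}$, $\cal T$ vanishes only on $\Ga$, and to first order.}
\end{equation}
This property survives conjugation-invariant perturbations which are small in $C^k$.

\smallskip\noindent{\it Step 2: holomorphic coordinates along $\Ga$.}
Let $S\subset\CP^2$ be the union of $\Ga$ with the three disjoint bidiscs $\{|w|\le e^{R+3},\,\si\le-2\}$. A bidisc with two short arcs attached is polynomially convex. So by the H\"ormander--Wermer Theorem \cite[Th.~3.1]{For}, $S$ has Stein neighbourhoods $S_\ep$ which contain the $\ep$-neighbourhood of $S$, and which lie within $C\ep$ of $\Ga$ outside a fixed neighbourhood of the bidiscs.

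Let $H$ be a function defined near $S$ up to $H\mapsto\pm H+{\rm const}$. Suppose that $\bar\pd H$ vanishes near the bidiscs, where we allow terms in $\log z$ and $\log w$, and vanishes to infinite order on $\Ga$. Solve $\bar\pd\psi=\bar\pd H$ on $S_\ep$ by H\"ormander's $L^2$ estimate, in the flat line bundle of signs twisted by the ideal sheaf of $\{W_0W_1W_2=0\}$. As in the proof of \cite[Th.~3.2]{For}, $\psi$ and all its derivatives are $O(\ep^N)$ on $S$, for every $N$. Thus $\ti H=H-\psi$ is a holomorphic approximation to $H$, and $zw$ divides $\ti H-H$ on the bidiscs. Symmetry under conjugation can be kept by averaging.

Along $\Ga$ the form $dd^c\phi_1$ is given by a real matrix with the same determinant as that of $Q$. So there is a real coframe $(dp,dq)$ along $\Ga$, unique up to an overall sign, such that $dp|_\Si=0$, $\Om_Y=-dp\w dq$ and $dd^c\phi_1=dd^cQ(\Re p,\Re q)$. For $\si\le-1$ it is $\pm(d\log w',d\log z)$. Integrate $dq$ along $\Ga$, and extend $q$ to a function of the kind just considered. The sign changes along each of the three arcs, so the monodromy of $\Re q$ is a reflection. We choose the constant of integration so that it is $\Re q\mapsto-\Re q$. The equations $\Om_Y=-dp\w dq$ and $p|_\Si=0$ determine $p$ to infinite order on $\Ga$.

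Now $dd^c$ of $\phi_1-Q(\Re p,\Re q)$ vanishes at the points of $\Ga$. So this function has the same 2-jet along $\Ga$ as $\Re H$, for some $H$ of the same kind, and we may take it to equal $\Re H$ for $\si\le-1$, apart from the third term of Step 1.

Approximate $q,H$ by $\ti q,\ti H$, and define $\ti p$ by $\Om_Y=-d\ti p\w d\ti q$, $\ti p|_\Si=0$. On a bidisc, $\pm\ti q=\log z'+{\rm const}$, where $zw$ divides $\log(z'/z)$. Hence $\Om_Y=-(1+z'wk)\,d\log w\w d\log z'$ with $k$ holomorphic. Integrating in $w$ gives $\pm\ti p=\log w'$, for a new $w'$ defined on the whole bidisc and satisfying (a).

Put $\ti\phi=Q(\Re\ti p,\Re\ti q)+\Re\ti H$. Add to $\phi_1$ a cut-off of the difference between $\ti\phi$ and $Q(\Re p,\Re q)+\Re H$ on the bidiscs, and an extension of the 2-jet of this difference along $\Ga$. This is as small in $C^k$ as we like. We get a potential $\phi_2$ satisfying \eqref{fold}, and also (a) and (b) with $e^{-5}\de$ in place of $\de$. The function $\varphi=\phi_2-\ti\phi$ vanishes to third order on $\Ga$, and identically near $\Si\cap\{\si\le-3\}$.

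\smallskip\noindent{\it Step 3: flattening.}
Pass from $(\ti p,\ti q)$ to coordinates \eqref{std} in which $\Ga=\{x=y=v=0\}$ and conjugation is $(x,y)\mapsto(-x,-y)$. Let $\chi$ be an even cut-off function equal to 1 on $[-2,2]$. For $\kappa>0$ small, and then $\ep$ small, put
\[
\phi=\phi_2-\chi(x/\ep)\,\chi(y/\kappa\ep)\,\chi(v/\ep)\,\varphi .
\]
The points of $\Si$ with $|x|<2\ep$ or $\si\le-3$ are now flat. The K\"ahler form has changed by $O(\ep^{1-j})$ in $C^j$, with constants depending on $\kappa$. Proposition \ref{surf}, with (B) near infinity, gives a new SL fibration.

By Allard's Theorem each new fibre is the graph of a $C^1$-small function $\nu$ over an old one, which we choose so that $\nu$ has mean zero. The equation for $\nu$ has a source of size $O(\ep)$, supported on boundedly many discs of radius $O(\ep)$. So $\|\nu\|_{W^{1,4}}=O(\ep^{3/2})$, and Schauder estimates at scale $\ep$ give $|\nabla\nu|=O(\ep)$. By \eqref{fold}, a point which is neither flat nor transverse has $2\ep\le|x|\le C_\kappa\ep$.

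Suppose such points exist for a sequence $\ep\to0$. Divide $x,y$ by $\ep$, and the increments of $u,v$ by $\ep^2$, and take a limit. The old fibre gives $v_x(x,0)=c_0x$, where $|c_0|$ is bounded below by \eqref{fold}. By \eqref{lin} the limit $(\hat u,\hat v)$ of $\nu$ satisfies
\[
\hat u_x=\hat v_y,\qquad\hat v_x+\hat u_y=\pd_x\bigl(\chi(x)\chi(y/\kappa)B(x,y)\bigr),
\]
where $B$ is the quadratic part of $\varphi_v|_{v=0}$. Its gradient lies in $L^4(\R^2)$. So $\hat v_x$ is the convolution of $\pd_x^2\bigl(\chi(x)\chi(y/\kappa)B\bigr)$ with a kernel of size $(x^2+y^2)^{-1/2}$. Thus $|\hat v_x|\le C\kappa|\log\kappa|$, with $C$ independent of $\kappa$. A nontransverse point requires $c_0x+\hat v_x(x,0)=0$ with $|x|\ge2$, which is impossible for small $\kappa$. Finally, the fibres near $|W_0|=|W_1|=|W_2|$ still meet $\Si$, and are transverse to it.
\end{proof}

\section{$\mathrm U(1)$-invariant fibres near a negative vertex}\label{s4}

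\subsection{The model}

From now on $Y=\{Z_0Z_1Z_2\ne0\}\subset\CP^2$ and $\Si=\{Z_0^5+Z_1^5+Z_2^5=0\}$. We pull back Theorem \ref{plane} by $W_j=Z_j^5$, divide $\phi$, $Q$ and $\Om_Y$ by 25, and keep the same notation. On a leg we now have $w=Z_1/Z_0$, $z=Z_2/Z_0$ and $\Si=\{w'^5=-1\}$. Put
\[
(\xi,\eta)=\frac{(Z_3,Z_4)}{(tZ_0Z_1Z_2)^{1/3}},\quad r^2=|\xi|^2+|\eta|^2,\quad P=\frac{Z_0^5+Z_1^5+Z_2^5}{(Z_0Z_1Z_2)^{5/3}},\quad\tau=|t|^{1/3}.
\]
The choice of roots will not matter. Our model is
\[
M_t=\{Z_0\cdots Z_4=t(Z_0^5+Z_1^5+Z_2^5)\}=\{\xi\eta=t^{1/3}P\},\qquad\Om=-i\,d\log\xi\w\Om_Y .
\]
The circle acts by $(e^{i\theta}\xi,e^{-i\theta}\eta)$, fixing a copy of $\Si$. On a leg put $P'=(1+w'^5)/(w'z')^{5/3}$ and $(\xi',\eta')=(P'/P)^{1/2}(\xi,\eta)$. In the primed coordinates $(M_t,\Om)$ takes the form (D), and so has a $T^2$-action. Let $\Xi$ be a potential on $\C^2$ depending only on $|\xi|,|\eta|$, equal to $r^2+O(r^4)$ near 0 and growing like $\log^2r$.

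\begin{lemma}\label{model}
Given $R>1$, we can choose $\phi$ and a potential $\Phi$ in $\xi,\eta$ and the point of $Y$, independent of $t$ and of $\arg\xi,\arg\eta$, such that:
\begin{itemize}
\item[\rm(a)] $\Phi-Q-\Xi$ vanishes for $r\ge R+1$, and tends to zero at infinity with all its derivatives.
\item[\rm(b)] On each {\rm leg zone} $\{r\le R,\ |\log|w||\le R,\ |z|\le\de\}$ the form $dd^c\Phi$ is $T^2$-invariant. For small $z$ we have $\Phi=\phi+\Xi(\xi',\eta')$ there.
\item[\rm(c)] Near the compact set $\Si_0=\Si\sm\bigcup\{|z'|<\de/4\}$ we have $\Phi=\phi+e^\beta r^2$, with $\beta$ a smooth function on $Y$. Near the nontransverse points of $\Si_0$ we have $e^\beta|P|=|p|$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Theorem \ref{plane} with $5R+5$ in place of $R$. If $\ep_0$ is small, we may add cut-offs of $\phi-Q$ and of $\Xi(\xi',\eta')-\Xi(\xi,\eta)$ to $Q+\Xi$, and get a potential $\Phi_1$ satisfying (a) and (b). Choose $\beta$ as in (c). Let $D$ be $\phi+e^\beta r^2-\Phi_1$ times a cut-off function on $Y$, which is 1 near $\Si_0$ and invariant on the legs. Then $D=O(r^2)$, and $dd^c(\Phi_1+sD)>0$ along $r=0$ for $0\le s\le1$. Take $\Phi=\Phi_1+\chi(N^{-1}\log r)D$, where $\chi$ is 1 on $(-\infty,-2]$ and 0 on $[-1,\infty)$. The derivatives of $\chi$ contribute $O(1/N)$, so this works for large $N$.
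\end{proof}

The K\"ahler quotient of $M_t$ at level $4a$ is $(Y,\om_a,\Om_Y)$, where $\om_a$ has a potential which is smooth except on $\Si$ when $a=0$. A {\it leaf} is an admissible SL torus for $\om_a$, with $a\ne0$. A {\it limit leaf} is a Hausdorff limit of leaves lying in a compact set, as $a\to0$ with $t$ fixed. By (A), its preimage in the zero level is the support of an SL cycle. The rest of this section proves:

\begin{theorem}\label{neg}
If $t$ is small, then:
\begin{itemize}
\item[\rm(a)] Two limit leaves which meet $\Si$ only within $\Si_0$ are disjoint or equal. Any sequence of leaves converging to one of them does so with multiplicity one.
\item[\rm(b)] There is a limit leaf such that it and all nearby limit leaves meet $\Si$ in a finite nonempty set, at each point of which the preimage has a Harvey--Lawson tangent cone.
\end{itemize}
\end{theorem}

\subsection{The leaves for small $t$}

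Let $0<|a|\le\tau^2$. Away from $\Si$, the forms $\om_a$ converge smoothly to $\om=dd^c\phi$ as $t\to0$. Near $\Si_0$ we have $\om_a=\om+dd^c\Psi$, where
\begin{equation}\label{red}
\Psi=2m-2|a|\log(|a|+m)+2|a|\beta,\qquad m=\bigl(a^2+\tau^2e^{2\beta}|P|^2\bigr)^{1/2}.
\end{equation}
Take local coordinates with $\Si=\{p=0\}$ and $\Om_Y=i\,dp\w dq$. The metric of $\om_a$ is uniformly equivalent to $\Lambda|dp|^2+|dq|^2$, with $\Lambda=1+\tau^2/m$. Hence on a leaf, measured against $\Re\Om_Y$, all coordinate 2-forms are bounded except $dq\w d\bar q$, which is $O(\Lambda^{1/2})$. Note that $|p|\Lambda^{1/2}\le C(|p|+\tau)$.

\begin{lemma}\label{conv}
Let $L_k$ be leaves with $\tau_k\to0$ and $|a_k|\le\tau_k^2$, containing points which converge to a point of $\Si_0$. Then $L_k$ converges, as a current and in the Hausdorff sense, to the fibre of Theorem \ref{plane} through that point.

Suppose we dilate about these points by $1/\rho_k$, where $\tau_k\ll\rho_k\to0$, and that the dilated areas are locally bounded. Then a subsequence converges locally, in both senses, to an SL cycle for the constant limiting structure.
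\end{lemma}

\begin{proof}
Let $A(\rho)$ be the area of a leaf in a coordinate ball of radius $\rho$ about one of its points. We claim that $A(\rho)\ge c\rho^2$ for $\tau\le\rho\le c$. The monotonicity formula gives this when $\rho\le|p|+\tau$ at the centre: apply it in $Y$ if $|p|\ge\tau$, and otherwise in $M_t$ dilated by $1/\tau$. Now suppose $A(\rho)\le\ep^2\rho^2$, with $\ep$ small and $\rho\ge10\tau$. By the case just proved, $|p|+\tau\le C\ep\rho$ on the part of the leaf within distance $3\rho/4$. Write $\Re\Om_Y=d\vartheta$, with $\vartheta=\Re(ip\,dq)$. Stokes' Theorem with a cut-off gives $A(\rho/2)\le C\ep A(\rho)\le\ep^2(\rho/2)^2$, and also $\rho/2\ge10\tau$. This can be repeated indefinitely, which is absurd. The claim follows.

Let $\mu$ be a limit of the area measures. Applying Stokes' Theorem to $\vartheta$ with a cut-off in $|p|/s$ gives, locally, $\mu(\Si)\le C\mu(s\le|p|\le2s)+Cs$. So $\mu(\Si)=0$. Away from $\Si$ a subsequence converges to an SL current $L$, by (A). Any test 2-form is $g\om+\psi$ with $\psi|_{T\Si}=0$. Then $\psi$ is bounded against $\Re\Om_Y$ on the leaves, so $\int_{L_k}\psi\to\int_L\psi$. Also $\int_{L_k}g\om=\int_{L_k}dg\w d^c\Psi=O(\tau_k)$, as $d\Psi=O(\tau)\,dp+O(m)\,dq$. So $L_k\to L$ as currents across $\Si$, and $\pd L=0$. The claim gives Hausdorff convergence. The same proof works after dilation.

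Without dilation, we apply this in a neighbourhood of the fibre. Forms pulled back from compactly supported 2-forms on the base have integral zero on $L_k$, as $F^2=0$. So $L$ consists of fibres. Connectedness and area show that it is one fibre, with multiplicity one.
\end{proof}

\subsection{Flat points}

Take a flat point of $\Si_0$ near which $e^\beta|P|=|p|$, and coordinates \eqref{std} centred there. By \eqref{red},
\[
\om_a=\la_a\,dv\w dy+dx\w du,\qquad1\le\la_a(|p|)\le\la_0=1+c/|p|,
\]
where $c$ depends on $t$. The planes parallel to $e^{i\alpha}\R\times ie^{-i\alpha}\R$ are SL for every $a$. Call them {\it product planes}. After a rotation $(p,q)\mapsto(e^{i\alpha}p,e^{-i\alpha}q)$, the fibre of Theorem \ref{plane} is transverse at 0 to the product planes $x=y=0$ and $u=v=0$. By Lemma \ref{conv} and positivity of intersections, for small $t$ a leaf passing near 0 meets each nearby parallel of these planes once locally, and transversely. So it is locally the graph of a bounded {\it injective} map $(u,v)$ on a fixed rectangle $S$ centred at 0, with
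\begin{equation}\label{joyce}
u_x=v_y,\qquad u_y=-\la_av_x .
\end{equation}
We now fix $t$. Apart from the constant term in $\la_a$, these are the equations of \cite{Joy,JoyU}. The use below of translations, reflection and winding numbers is taken from \cite[III]{JoyU}. We give proofs because we have no control of boundary data.

\begin{lemma}
These solutions are equicontinuous in the interior of $S$, as $a\to0$.
\end{lemma}

\begin{proof}
Both $u$ and $v$ satisfy the maximum principle. As $(u,v)$ is injective, with Jacobian $u_x^2+\la_av_x^2$, for any function $b\ge0$ we have
\begin{equation}\label{en}
\int_Sb(v)(u_x^2+\la_av_x^2)\le C\int_{-C}^Cb(v)\,dv .
\end{equation}
With $b=1$, the Courant--Lebesgue Lemma deals with $v$, and with $u$ away from $y=0$. At a point of the axis, say 0, it is enough to surround the point by a rectangle, of size bounded below, on whose boundary $u$ varies by $O(\ep)$.

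Let $s=2^{-n}$ and $\rho=ns/\ep^2$. Take $1/b=|v|+(s|v|)^{1/2}$. Then \eqref{en} is at most $Cn$, and $\la_a/b\le C(1+(s/|y|)^{1/2})$. By Cauchy--Schwarz the integral of $|u_y|=\la_a|v_x|$ over $\{|x|\le2\rho,\,|y|\le2s\}$ is at most $C(n\rho s)^{1/2}=C\ep\rho$. This gives vertical sides in $\rho\le|x|\le2\rho$. Let $E_n$ be the integral of $u_x^2$ over $s\le|y|\le2s$. There are horizontal sides in this set on which $u$ varies by at most $C(nE_n)^{1/2}/\ep$. Since $\sum E_n\le C$ and $\sum1/n=\infty$, we have $nE_n\le\ep^4$ for some large $n$, in a range independent of the solution.
\end{proof}

So a limit leaf is locally the graph of a uniform limit of such solutions, which we call a {\it limit solution}. It is smooth and solves \eqref{joyce} with $a=0$, except at its {\it singular points} $y=v=0$. Its {\it reflection} $(u(x,-y),-v(x,-y))$ is also a limit solution.

\begin{lemma}\label{sym}
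Let $(u,v)$ be continuous on $S$, and a smooth solution of \eqref{joyce} with $a=0$ away from its singular points. Suppose an interval of the axis is singular. Then $(u,v)$ is {\rm symmetric}, that is, equal to its reflection. Near the axis, $u$ and $g=v/y$ are real analytic functions of $(x,|y|)$, and $g=u_x$ on the axis. The solution is determined by the values of $u$ on any interval of the axis.
\end{lemma}

\begin{proof}
Let $v=0$ on $[-x_0,x_0]$, and consider $0<y\le y_0<\frac12$, where $(\la_0v_x)_x+v_{yy}=0$. Put $\bar v=\ep+b(x)(y-y^2)$, with $b=K(x_0^2-x^2)^{-2}$. At a point where $\bar v=v$ we have
$(\la_0\bar v_x)_x+\bar v_{yy}\le Cb''/b-2b$,
which is negative for $K\ge K_0$. So $\bar v$ cannot touch $v$ from above in the interior. Decreasing $K$ from $\infty$, and then letting $\ep\to0$, shows that $g$ is locally bounded above. Likewise it is bounded below.

Put $y=|s|^2/4$ with $s\in\R^4$. The equation becomes
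\[
\pd_x\bigl((y+c(1+g^2)^{-1/2})g_x\bigr)+\Delta_sg=0,\qquad\Delta_s=y\pd_y^2+2\pd_y .
\]
This is uniformly elliptic in $\R^5$, and the line $s=0$ has zero capacity. So $g$ is a weak solution across the line. It is H\"older continuous by De Giorgi's Theorem, hence smooth, and hence analytic. So $g=\sum g_n(x)y^n$, and the equation determines $(n+1)(n+2)g_{n+1}$ from $g_0,\ldots,g_n$. By \eqref{joyce}, $u$ is also analytic in $(x,y)$, and $g_0=u_x(x,0)$. The reflected solution has the same $u(x,0)$, so the two agree near the interval. They agree everywhere by unique continuation in $y>0$.
\end{proof}

\begin{proposition}\label{flat}
The difference $D=(u'-u,v'-v)$ of two distinct limit solutions has isolated zeroes in the interior of $S$, each of positive index.
\end{proposition}

\begin{proof}
By unique continuation and Lemma \ref{sym}, $D$ does not vanish on an open set, nor on an interval of the axis. Its nonsingular zeroes are isolated and have positive index. So every point lies in arbitrarily small rectangles with no zeroes on the boundary. We may translate either solution in $q$. Consider the property
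\begin{itemize}
\item[$(*)$] After any small translation, $D$ has nonnegative degree on every relatively compact open set with no zeroes on its boundary.
\end{itemize}
It is enough to prove $(*)$, and that the degree on a small rectangle about a zero is positive.

Suppose both solutions are symmetric. Then $u'-u$ is analytic on the axis, and by Lemma \ref{sym} its simple zeroes are zeroes of $D$ of index 1. A generic small translation in $u$ makes all its zeroes simple, and we can arrange to keep one near any given zero. This proves both statements, so we now exclude this case.

Assume $(*)$, and suppose that the degree on a rectangle about a zero $(0,0)$ vanishes. Then no small translation produces a nonsingular zero in it. So $(0,0)$ is singular, and $v(x,y)\ne v'(x',y)$ for all small $x,x'$ and small $y\ne0$. If the sign of $v'-v$ differed for $y>0$ and $y<0$, both $v$ and $v'$ would vanish on an interval, and both solutions would be symmetric. So we may suppose that
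\begin{equation}\label{ord}
v(x,y)<v'(x',y)\quad\text{for all small $x,x'$ and small $y\ne0$.}
\end{equation}
If one solution is symmetric, replace it by the reflection of the other. Then \eqref{ord} still holds, and neither is symmetric. Now $v\le0\le v'$ on the axis near 0. Choose small intervals $I,I'$ about 0, with $v(x,0)<0$ at the ends of $I$ and $v'(x,0)>0$ at the ends of $I'$. Put $M(y)=\max_Iv$ and $M'(y)=\min_{I'}v'$. For constant $k$, the functions $v-ky$ and $v'-ky$ inherit the maximum principle from the approximating solutions. Applying it on $I\times[-s,s]$ and $I'\times[-s,s]$, for small $s$, gives
\[
0=2v(0,0)\le M(s)+M(-s)<M'(s)+M'(-s)\le2v'(0,0)=0,
\]
a contradiction.

It remains to prove $(*)$. If the two solutions are limits along the same sequence $a_k\to0$, it follows from positivity of intersections. So the proposition holds for a limit solution and its reflection. This shows that a nonsymmetric limit solution has isolated singular points. For a general pair, a generic small translation in $u$ therefore makes all zeroes nonsingular, and $(*)$ follows.
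\end{proof}

\subsection{Transverse points}

\begin{proposition}\label{HLpt}
Let $\Si_1\subset\Si_0$ be a compact set of transverse points. If $t$ is small and a limit leaf contains a point of $\Si_1$, then its preimage has a unique tangent cone there, which is a Harvey--Lawson cone of multiplicity one.
\end{proposition}

\begin{proof}
By Lemma \ref{cone} it is enough to show that the density is less than 2. For the set of tangent cones is connected. Moreover a plane cannot occur: by Allard's Theorem the approximating 3-folds would contain invariant discs, and hence fixed points, although $a\ne0$.

Suppose there are points $P_k\in\Si_1$ of density at least 2, with $\tau_k\to0$. Approximate the limit leaves by leaves $L_k$, so closely that the two have the same limits after dilation by $1/\tau_k$. Take real affine coordinates $(\zeta,\upsilon)\in\C^2$ centred at $P_k$, unitary at $P_k$ for the structure $J$ of $\om$, with $\upsilon=0$ tangent to the fibre of Theorem \ref{plane}. Fix $\ep$ small, so that the cone $|\upsilon|\le\ep|\zeta|$ meets $\Si$ only at 0, and fix $\rho_0\ll\ep$. Let $\rho_k\ge\tau_k$ be least such that $L_k$ lies in this cone at distances between $\rho_k$ and $\rho_0$. By Lemma \ref{conv}, $\rho_k\to0$, and this part of $L_k$ has degree one over the $\zeta$-plane.

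We first show that $\rho_k=O(\tau_k)$. Stokes' Theorem for a radial primitive of $\Re\Om_Y$, with a cut-off in $|\zeta|$, gives $A(\rho)\le C\rho^2+C\ep A(2\rho)$. Hence $A(\rho)\le C\rho^2$ for $\rho\ge\rho_k$. On the cone, $J$ differs from a constant by $O(|\zeta|+\tau_k/|\zeta|)$. So by (A), if $\ep$ is small and $N$ is large, $L_k$ is a graph $\upsilon(\zeta)$ with $|\nabla\upsilon|\le1$ over $N\rho_k\le|\zeta|\le\rho_0/2$. There $|\bar\pd\upsilon|\le C(|\zeta|+\tau_k/|\zeta|)$, and $|\upsilon|\le C\rho_0^2$ on the outer circle. Cut $\upsilon$ off near the inner circle, apply the Cauchy--Pompeiu formula at $\zeta$ and at 0, and subtract. This gives
\[
|\upsilon|\le C\rho_0|\zeta|+CN\rho_k\log(2|\zeta|/N\rho_k).
\]
Suppose $\rho_k/\tau_k\to\infty$, and dilate by $1/\rho_k$. By Lemma \ref{conv} the limit is a holomorphic curve of degree one through 0. So it is a line, of slope at most $C\rho_0<\ep$. Hausdorff convergence then contradicts the choice of $\rho_k$.

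Now dilate $M_t$ by $1/\tau_k$. By (A) we get a limiting SL cycle of density at least 2 at the origin. After a linear change of coordinates, its quotient $L\subset\C^2$ is SL for $\la_0\,dv\w dy+dx\w du$, with $\la_0=1+c/|p|$. Near infinity it has degree one in a narrow cone about an SL plane transverse to $\Si$. This cone misses the product planes through 0, if $\ep$ was small enough. So each product plane disjoint from $\Si$ meets $L$ exactly once, transversely.

It follows that $L\sm\Si$ is smooth of multiplicity one. It is nowhere tangent to a product plane, since a local intersection number of two or more would persist for a parallel plane missing $\Si$. Thus $p:L\sm\Si\to\C^*$ is a proper local diffeomorphism, with one sheet. The SL equations now say that $(x,-u)=\nabla\psi(v,y)$, with $\det D^2\psi=1+c/|p|$ for $p\ne0$. Here $\psi$ is single-valued, as its gradient is locally bounded. Replacing $(p,q)$ by $(ip,-iq)$ if necessary, $\psi$ is convex.

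The loop $|p|=s$ on $L_k$ bounds in $L_k$, so any primitive of $\om_a$ has zero period on it. Letting $k\to\infty$ and then $s\to0$ shows that the subdifferential $\pd\psi(0)$ has zero area. It is not a segment. For otherwise, rotating the segment to be parallel to the $x$-axis, $L$ would be the graph of a continuous $(u,v)$, and Lemma \ref{sym} would make $L\cap\Si$ unbounded. So $\psi$ is an Alexandrov solution, with $\nabla\psi(0)=0$.

Daskalopoulos and Savin \cite[Th.~1.5, Rem.~1.6]{DS} show that a convex solution of $\det D^2\psi=|p|^\alpha g$ in the plane, with $-2<\alpha<0$, $g>0$ H\"older and $\psi(0)=0$, $\nabla\psi(0)=0$, is asymptotic at 0 to a positive multiple of $|p|^{2+\alpha/2}$. Take $\alpha=-1$. By convexity the gradients are asymptotic too, so the tangent cone of our cycle is a Harvey--Lawson cone. Its density is $\pi/\sqrt3<2$, a contradiction.
\end{proof}

\begin{lemma}\label{HLpos}
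Two limit leaves through a point of $\Si_1$ either agree near it, or have an isolated intersection there of positive index.
\end{lemma}

\begin{proof}
By Proposition \ref{HLpt} and (A), each is a graph $q=q(p)$, asymptotic with its first derivatives to $\pm c\,\bar p\,|p|^{-1/2}$. If the signs differ, the graphs induce opposite orientations on the $p$-plane and their difference has degree $-1$. So the index is 1.

Suppose the signs agree, and let $g_{p\bar p},g_{p\bar q},g_{q\bar q}$ be the coefficients of $\om_0$. The SL equations say that $q_{\bar p}$ is real and
\[
q_{\bar p}^2=|q_p|^2+\bigl(g_{p\bar p}+2\Re(g_{p\bar q}\overline{q_p})\bigr)/g_{q\bar q}.
\]
By \eqref{red}, $g_{p\bar p}$ and its $q$-derivatives are $O(1/|p|)$, and the other coefficients and their $q$-derivatives are bounded. Also $|q_{\bar p}|\asymp|p|^{-1/2}$ and $|q_p/q_{\bar p}|\to\frac13$. So near 0 the difference $D\in W^{1,3}$ of the graphs satisfies
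$|D_{\bar p}|\le\frac12|D_p|+C|p|^{-1/2}|D|$.
As $|p|^{-1/2}\in L^3$, the Bers--Nirenberg representation \cite{BN} gives $D=e^sH\circ\chi$, with $s$ continuous, $H$ holomorphic and $\chi$ quasiconformal. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg}]
Cover the nontransverse points of $\Si_0$ by finitely many neighbourhoods to which Proposition \ref{flat} applies, and the rest by a compact set $\Si_1$ of transverse points. Take $t$ small enough for all of these. A limit leaf is a $J$-holomorphic curve off $\Si$, and a topological disc of multiplicity one near each of its points on $\Si_0$. So it is a finite union of irreducible components, each a cycle. By Proposition \ref{flat} and Lemma \ref{HLpos}, distinct components, of the same or of different limit leaves, meet in isolated points of positive index. The intersection form of $Y$ is zero, so they do not meet. As limit leaves are connected, they are irreducible, and disjoint or equal. A limit leaf which misses $\Si$ is a smooth limit, as in Proposition \ref{surf}. This proves (a).

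For (b), take a fibre as in the last part of Theorem \ref{plane}(c), and let $\Si_1$ contain a neighbourhood of its points on $\Si$. By Lemma \ref{conv}, limit leaves passing near one of these points meet $\Si$ only in $\Si_1$, and have local intersection number $\pm1$ with $\Si$. Now apply Proposition \ref{HLpt}.
\end{proof}

\section{Changing the torus action along an edge}\label{s5}

Let $M=Y_5\times\C^*_z$, with $\Om=i\,d\log\xi_1\w d\log w\w d\log z$. The torus $T^2$ acts by rotating $(\xi_1,\xi_2)$ and $z$. For $\rho\ge2$ put
$M_\rho=\{|\xi_1|,|\xi_2|<\rho^3,\ |w|^{\pm1},|z|^{\pm1}<\rho\}$.

\subsection{A factorization theorem}

\begin{definition}
A {\it transformation} $g=(\bar g,h)$ consists of a holomorphic map $\bar g:M_\rho\to M$ preserving $\Om$, and a holomorphic function $h$. We compose transformations as the maps $(m,s)\mapsto(\bar g(m),s+h(m))$ of $M\times\C$, and write $\|g\|_\rho$ for the uniform distance from the identity. They act on potentials by $g^*\Phi=\Phi\circ\bar g+\Re h$. Call $g$ {\it elementary} if it commutes with a circle in $T^2$ that acts nontrivially on $z$.
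\end{definition}

The next result was suggested by the formal factorization by slopes of Kontsevich and Soibelman \cite{KS}. Its proof is a Newton iteration.

\begin{proposition}\label{fact}
If $\|g\|_{\rho+3}$ is small, there are elementary transformations $g_n$ on $M_{\rho+1}$ with $g_n\cdots g_1\to g$ on $M_\rho$. For each $k$, the number $\sup_nn^k\|g_n\|_{\rho+1}$ is finite, and tends to zero with $\|g\|_{\rho+3}$.
\end{proposition}

\begin{proof}
We describe one step, in which $\|g\|\le\ep$ and we reduce the radius by $\si$. In the local coordinates $(\xi_1,\xi_2,\log z)$, the difference $\bar g-{\rm id}$ is a vector field $V$ with divergence $O(\si^{-C}\ep^2)$. Split $(V,h)$ into components $(V_m,h_m)$ of weights $m\in\Z^2$. On a smaller domain they, and their divergences, gain a factor $e^{-c\si|m|}$. So we may discard those with $|m|>N=\si^{-1}\log^2\ep$, with error $O(\si^{-C}\ep^2)$.

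We correct each $V_m$ by $O(\si^{-C}\ep^2)$ to make it divergence free. If $m\ne0$, subtract ${\rm div}V_m$ times a suitable multiple of a generator of the action. If $m=0$, the $w$-component is $e(w)\,w\pd_w$, where $e$ vanishes at the roots of $1+w^5$ and $we'={\rm div}V_0$. So $e=O(\si^{-C}\ep^2)$, and we subtract an invariant lift of $e\,w\pd_w$.

The flow of $(V_m,h_m)$ is elementary unless $m=(0,k)$ with $k\ne0$. In that case we write it as a sum of four brackets. Let $Z=z\pd_z$, and let $X_j$ be the holomorphic Hamiltonian field of $\xi_j$ on $Y_5$. We have $k\,\iota_{V_m}\Om=d(\iota_Z\iota_{V_m}\Om)$ and $\iota_Z\iota_{V_m}\Om=z^k(f_1\,d\xi_1+f_2\,d\xi_2)$, for functions $f_1,f_2$ on $Y_5$ of weights $-1,1$. For divergence free $A,B$ we have $\iota_{[A,B]}\Om=d(\iota_A\iota_B\Om)$. So $V_m$ is a linear combination of the $[z^kX_j,f_jZ]$. Also $X_1\xi_2$ is a nowhere zero function of $w$, so $h_m=z^kb(w)X_1\xi_2$, and
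\[
h_m=X_1(z^k\xi_2b)-k^{-1}(\xi_2Z)(z^kX_1b).
\]
Every entry in these four brackets has first weight $\pm1$, so its flow is elementary. Scale the two entries of each bracket to have size $O(\si^{-C}\ep^{1/2})$. The commutator of their flows then agrees with the flow of the bracket up to $O(\si^{-C}\ep^{3/2})$.

Thus $g=g'g_l\cdots g_1$, where $l\le CN^2$, the $g_i$ are elementary of size $O(\si^{-C}\ep^{1/2})$, and $\|g'\|\le C(N/\si)^C\ep^{3/2}$. Iterate, with $\si_j=2^{-j}$ and $\ep_j=\ep^{(5/4)^j}$ for $j\ge0$. Both $1/\si_j$ and the number of factors used up to step $j$ are bounded by powers of $|\log\ep_j|$. So the iteration closes, and the factors in step $j$ have size at most $\ep_j^{1/3}$. This gives the stated decay.
\end{proof}

\subsection{Interpolating between two fibrations}

Let $\Phi$ be a $T^2$-invariant potential on $M$, with moment maps $a$ and $e$ for the rotations of $(\xi_1,\xi_2)$ and of $z$. Put $b=\log|w|$, and suppose that the SL fibration $f=(a,b,e)$ is proper onto $\R^3$.

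\begin{theorem}\label{edge}
Given $R>2$ there is $\rho$ such that if $\|g\|_{\rho+3}$ is small, then $M_\rho$ has a potential $\ti\Phi$ equal to $\Phi$ for $e\le-1$ and to $g^*\Phi$ for $e\ge1$. An open subset of $M_\rho$ has a proper SL fibration $\ti f$ for $\ti\Phi$ over $(-R,R)^3$, with connected fibres, equal to $f$ for $e\le-1$ and to $f\circ\bar g$ for $e\ge1$. Nonsingular fibres are dense. As $\|g\|_{\rho+3}\to0$ we have $\ti\Phi\to\Phi$ smoothly and $\ti f\to f$ uniformly, and the fibres converge smoothly away from $a=b=0$.
\end{theorem}

\begin{proof}
Take $M_{\rho-1}\supset f^{-1}([-2R,2R]^3)$. Let $g_n$ be as in Proposition \ref{fact}, and put $G_n=g_n\cdots g_1$ and $e_n=-1/2n$. Let $\chi_n$ increase from 0 to 1 in the middle third of $[e_n,e_{n+1}]$, with each derivative bounded by a power of $n$. Define
\[
u_n=\chi_n(e)(g_n^*\Phi-\Phi),\qquad\ti\Phi=\Phi+\sum_{n\ge1}u_n\circ\bar G_{n-1}.
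\]
The series converges smoothly and is small. The {\it walls} $\{e\circ\bar G_{n-1}=e_n\}$ are disjoint and ordered, and converge to $\{e\circ\bar g=0\}$. Between the $n$th wall and the next, $\ti\Phi=G_{n-1}^*(\Phi+u_n)$. Beyond the limit wall, $\ti\Phi=g^*\Phi$.

Let $\Phi_n=\Phi+\chi u_n$, where $\chi$ is invariant, supported in $M_\rho$, and 1 on $M_{\rho-1}$. Then $\Phi_n$ is invariant under a circle of weights $(k,l)$, with $l\ne0$. On the cover where $z^{1/l}$ is defined this circle acts freely, with complex quotient $Y_5$. Proposition \ref{surf} applies at every level of its moment map $\mu$, and by uniqueness the result is invariant under the covering group. So we get a proper SL fibration $f_n=(a',b',e'):M\to\R^3$ for $\Phi_n$, where $(a',b')=\Pi$ and $ka'+le'=\mu$.

By \eqref{per} and the last statement of Proposition \ref{surf}, for $|a|,|b|\le R+1$ we have $f_n=f$ near $\{e=e_n\}$, and $f_n=f\circ\bar g_n$ near $\{e\circ\bar g_n=e_{n+1}\}$. Suppose $n\to\infty$ or $\|g\|\to0$. Then $\Phi_n\to\Phi$ smoothly. By (B) and (C), the fibres of $f_n$ and their periods converge to those of $f$ away from $a=b=0$. The remaining points must have $(a',b')$ small, so $(a',b')\to(a,b)$ uniformly.

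It follows that $f_n^{-1}\bigl((-R,R)^2\times[e_n,e_{n+1}]\bigr)$ lies in $M_{\rho-1}$, between the two hypersurfaces just named. Define $\ti f=f_n\circ\bar G_{n-1}$ on its preimage under $\bar G_{n-1}$. Put $\ti f=f$ before the first wall, and $\ti f=f\circ\bar g$ on and beyond the limit wall. These definitions agree near each wall. Continuity at the limit wall follows from the uniform convergence of $(a',b')$, and from $e_n\to0$.
\end{proof}

\section{A global SL fibration of the quintic}\label{s6}

\subsection{A reference metric and its nonsingular fibres}

Let $G$ be a radial potential on $\C$, equal to $|Z|^2$ near 0 and to $\frac12\log^2|Z|$ plus a constant for large $|Z|$. Its moment map is $\mu(Z)=\log^+|Z|+O(1)$. Put $\ell=-\log|t|$. Let $\om_t$ be the K\"ahler form on $\CP^4$ obtained by reducing $\C^5$ at the level $\sum\mu(Z_i)=\ell$. It has potential
\[
\Phi_t=\min_s\Bigl(\ell s+\sum G(e^{-s}Z_i)\Bigr).
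\]
We represent points by vectors in this level, so that $\prod\max(1,|Z_i|)\asymp|t|^{-1}$. The largest coordinate lies in the cylindrical end of $\C$. Hence $\om_t$ has bounded geometry, uniformly in $t$, in the charts obtained by fixing that coordinate and using $\log Z_i$ or $Z_i$ according as $|Z_i|\ge1$ or $|Z_i|\le1$. Distances and norms below refer to $\om_t$.

Where $Z_0,Z_1,Z_2$ all lie in the cylindrical end, completing the square gives
\begin{equation}\label{prod}
\om_t=dd^c\bigl(Q+\Xi(\xi,\eta)\bigr),\qquad\Xi=\min_s\bigl(\tfrac32s^2+G(e^{-s}\xi)+G(e^{-s}\eta)\bigr),
\end{equation}
in the notation of \S\ref{s4}. This is our choice of $\Xi$.

Order the coordinates so that $|Z_0|\ge\cdots\ge|Z_4|$, and put $\nu=|t|^2|Z_0|^5$. On $X_t$ we have
\begin{equation}\label{size}
\prod\min(1,|Z_i|)\asymp\nu\,\Bigl|\sum(Z_i/Z_0)^5\Bigr| .
\end{equation}
Call a point {\it regular} if $|Z_3|\ge1$ and $\min(\nu,|Z_1/Z_0|)\le\ep_1$, for a small constant $\ep_1$. Near the coordinate torus through it use $\log(Z_i/Z_0)$, $i=1,2,3$, as coordinates. Either $Z_4=O(\ep_1)$, or $Z_4$ is a monomial times $1+O(\ep_1^5)$. So $\om_t|_{X_t}$ is close to a $T^3$-invariant K\"ahler form of bounded geometry. The residue volume form is close to a multiple of the logarithmic one. Expanding the residue shows that its period on each of these tori is, up to sign, the same constant multiple of $\sum(5n)!\,t^{5n}/(n!)^5$. We normalize $\Om$ to have period $\pm(2\pi)^3$.

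By (B) we can now fix $\ep_1$ and $d$, independent of $t$, with the following property. If $u$ is sufficiently small in $C^k$ within distance $d$ of a regular point, then a neighbourhood of the point is fibred by SL tori for $\om_t+dd^cu$, of diameter less than $d$. We call them {\it regular tori}. By the uniqueness in (B), two regular tori are disjoint or equal.

Let $\cal N$ be the set of points of $X_t$ which are not regular, and ${\cal N}(s)$ its $s$-neighbourhood. By \eqref{size}, each point of ${\cal N}(6d)$ satisfies one of the following, with constants independent of $t$:
\begin{itemize}
\item[(L)] $|Z_1|\asymp|Z_0|$ and $\nu\gtrsim1$. Then $|Z_2|\lesssim|t|^{-1/5}$ and $|Z_2/Z_0|\lesssim|t|^{1/5}$.
\item[(P)] $|Z_3|\lesssim1$ and $\nu\lesssim1$. Then $|Z_2|\gtrsim|t|^{-1/5}$, $|Z_2/Z_0|\gtrsim|t|^{1/5}$ and $r\lesssim1$.
\end{itemize}
The two regimes meet where $|Z_2|\asymp|t|^{-1/5}$. There $|Z_0|\asymp|Z_1|\asymp|t|^{-2/5}$ and $|Z_3|\lesssim1$. Allowing for permutations, this gives thirty {\it corners}, of bounded diameter. In a corner, use the affine chart $Z_0=1$ and the coordinates
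\begin{equation}\label{corner}
\xi_1=t^{-2/5}Z_3,\quad\xi_2=t^{-3/5}Z_1Z_2Z_4,\quad w=Z_1,\quad z=t^{-1/5}Z_2 .
\end{equation}
Then $X_t$ converges to the manifold $M$ of \S\ref{s5} as $t\to0$. By \eqref{prod}, $\om_t$ has the potential $\Phi_\infty=Q(\log|w|,\log|z|)+\Xi$. This is independent of $t$ and satisfies the hypotheses of Theorem \ref{edge}. Its moment map $e$ is $\mu(Z_2)-\mu(Z_4)-\ell/5$. So the slabs $|e|\le1$ in the corners cut ${\cal N}(6d)$ into ten {\it line parts} of type (L), on the side $e<0$, and ten {\it plane parts} of type (P).

\subsection{Normal forms}

\begin{lemma}\label{normal}
Fix any constants in {\rm(L)} and {\rm(P)}, and let $t$ be small. On the region {\rm(L)} of $\CP^4$ there is a biholomorphism $\Psi_L$ taking $X_t$ to $\{Z_0\cdots Z_4=t(Z_0^5+Z_1^5)\}$. On the region {\rm(P)} there is one, $\Psi_P$, taking $X_t$ to $M_t$. Each takes $\Om$ to the logarithmic volume form, up to sign, and is $O(|t|^{1/2})$-close to the identity with all its derivatives.
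\end{lemma}

\begin{proof}
For (L), put $Z_1'=(Z_1^5+\cdots+Z_4^5)^{1/5}$ and $Z_2'=Z_1Z_2/Z_1'$. For (P), work on the larger domain where $|Z_3|,|Z_4|\le\min_{i\le2}|Z_i|$ and $|Z_i/Z_j|\gtrsim|t|^{1/5}$ for $i,j\le2$. By the Morse Lemma we may write $Z_3Z_4-t(Z_3^5+Z_4^5)/Z_0Z_1Z_2=Z_3'Z_4'$. Both changes have relative size $O(t)$. They take $X_t$ to the model, and $\Om$ to $h\Om_0$, where $\Om_0$ is logarithmic and $h=1+O(t)$ is holomorphic on the ambient domain.

By Moser's method it is now enough to find a holomorphic vector field $\sum b_iZ_i\pd_{Z_i}$ with $b_i=O(\ell^Ct)$, tangent to the model and of divergence $h-1$ on it. Let $\bar h$ be the average of $h$ under $T^2$ or $\mathrm U(1)$. Integrating along the orbits gives such a field for $h-\bar h$. On the model, $\bar h$ is a function on an annulus in $Z_1/Z_0$, or on a Reinhardt domain in $Y$. It is a period of $\Om$ over the orbits, so by the symmetry of $X_t$ it depends only on the ratios of the $W_i=Z_i^5$. It has mean 1, by our normalization of $\Om$. We need a field on this base, of divergence $\bar h-1$ and tangent to the locus $\sum W_i=0$, since such a field has an invariant lift.

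For (L), integrate from the point $W_1/W_0=-1$. For (P), averaging gives $(\bar h-1)\Om_Y=d\alpha$. After subtracting multiples of the $d\log(W_i/W_0)$, the restriction of $\alpha$ to the line $\sum W_i=0$ is $dk$ for some function $k$. By Cauchy's formula, $k$ is a sum of three functions, each holomorphic outside a small disc about one puncture. Each is a function of one ratio $W_i/W_j$, and so extends to a slightly smaller Reinhardt domain. The field dual to $\alpha-dk$ is as required. These operations lose at most a power of the diameter, which is $O(\ell)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\noindent{\it The K\"ahler form.}
Choose $R$ in Theorem \ref{edge} so large that the fibred region contains a neighbourhood of the corner. Then choose $R$ in Lemma \ref{model} so large that the leg zones contain a neighbourhood of $M_{\rho+3}$ in the coordinates \eqref{corner}. This fixes $\Phi$. By Lemma \ref{model}(a), $\Phi-Q-\Xi$ is as small as we like in $C^k$ outside a bounded subset of each plane region. Add these subsets to $\cal N$. They are far from the corners when $t$ is small. Only $t$ remains to be chosen.

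On the line and plane parts of ${\cal N}(6d)$ respectively, put
\[
u_L=\Phi_t\circ\Psi_L-\Phi_t,\qquad u_P=\Phi\circ\Psi_P-Q-\Xi .
\]
In a corner we have two volume-preserving identifications of $X_t$ with a domain in $M$. One is $\Psi_L$. The other is $\Psi_P$ followed by the primed coordinates of \S\ref{s4}. In the first $\Phi_\infty+u_L$, and in the second $\Phi_\infty+u_P$, equals $\Phi_\infty$ plus the real part of a holomorphic function. So the two are related by a transformation $g$. By Lemma \ref{normal} and Theorem \ref{plane}, $\|g\|_{\rho+3}\to0$ as $t\to0$.

Theorem \ref{edge} therefore joins $u_L$ to $u_P$ across each slab, giving a smooth function $u$ on ${\cal N}(6d)$. Outside $\cal N$ it is small in $C^k$. Cut it off between ${\cal N}(5d)$ and ${\cal N}(6d)$. Then $\om=\om_t+dd^cu$ is a smooth K\"ahler form on $X_t$. As $b^2(X_t)=1$, a multiple of it lies in any given K\"ahler class.

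\smallskip\noindent{\it The fibres.}
Through the points outside ${\cal N}(2d)$ we take the regular tori. Those which meet ${\cal N}(3d)$ lie in ${\cal N}(4d)$. So they are invariant under the local circle and torus actions, by (C). In the line parts they are fibres of the fibration (D), and in the corners they are fibres of $\ti f$, by (B). Consequently the fibres of (D) and of $\ti f$ through the points of ${\cal N}(3d)$ in the line parts and corners cannot leave ${\cal N}(4d)$. They agree on overlaps, and we take them as fibres. We also take the fibres of (D) in the leg zones which lie close to those meeting $\Si\cap\{|z'|<\de/2\}$.

We have now fibred an open set. Its complement consists of a compact $\mathrm U(1)$-invariant set $E$ in each plane part, which meets $\Si$ only within $\Si_0$. For $a\ne0$, cut off the potential of $\om_a$ far from the projection of the plane part, and add a large convex function of the $\log|Z_i/Z_0|$ which vanishes near that projection. Proposition \ref{surf} then gives a leaf through each point of $E$ at this level. A leaf which meets a fibre already constructed is equal to it, so the leaves through $E$ stay in $E$. We take their preimages as fibres. They are nonsingular.

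Every point of $E$ at level 0 is a limit of points at other levels, so it lies on a limit leaf, which again stays in $E$. By Theorem \ref{neg}(a) these limit leaves are disjoint, and we take their preimages as the remaining fibres. Thus $X_t$ is partitioned into connected supports of SL cycles.

\smallskip\noindent{\it The base.}
Let $f:X_t\to B$ be the quotient map. If $x_k\to x$, then the fibres through $x_k$ accumulate only on the fibre through $x$. At level 0 in $E$ this follows from Theorem \ref{neg}(a), and elsewhere it holds by construction. So $B$ is compact and Hausdorff. The maps (D) and $\ti f$ give charts for $B$ where they apply. Any other fibre has a smooth point near which the neighbouring fibres converge smoothly with multiplicity one. A small transverse 3-disc there meets each nearby fibre once, and gives a chart.

Hence $B$ is a closed topological 3-manifold. It is simply connected, because $X_t$ is simply connected and the fibres are connected. So $B\cong{\cal S}^3$, by Perelman's proof of the Poincar\'e Conjecture. Part (i) is clear from the construction, and part (ii) follows from Theorem \ref{neg}(b), the surface being $a=0$.

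Finally, suppose that $f$ is smooth for some smooth structure on $B$. The Hamiltonian flow of a function pulled back from $B$ preserves each nonsingular fibre, and so by continuity each fibre. It must therefore fix the isolated singular points in (ii). These fill an open subset of $\Si$, on which we get $df=0$. But then an open subset of $\Si$ lies in one of the fibres in (ii), which is false. This proves (iii).\hfill$\square$

\subsection{Conclusions}

Theorem \ref{main} shows that the existence part of the SYZ Conjecture holds for the quintics $X_t$ near the large complex structure limit, singular fibres included, if one may choose the almost Calabi--Yau metric. The strongest statement one would want is the same theorem for the Ricci-flat metric, and we have not proved it. Our method needs exact local symmetries, which that metric lacks. For the same reason we do not show that the fibration survives arbitrary small changes of $\om$. So the conjectures of \cite{Joy} on {\it generic} fibrations, and on the comparison with the mirror, are not settled here.

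\end{document}
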